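\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1in]{geometry}
\setlist[enumerate,1]{label=\roman*\textup{)},leftmargin=7mm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Poinc}{\mathrm{Poinc}}
\newcommand{\coeff}{\mathrm{coeff}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Qq}{\overline{\mathbf Q}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
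\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{A motivic Drinfeld lemma for shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a commutative multiplication on the Voevodsky motives of moduli stacks of $\GL_n$-shtukas.
On cuspidal cohomology it induces the factorization coming from Drinfeld's lemma, so the corresponding Tate classes are algebraic, for every $n$ and any number of legs.
The construction uses Whittaker models to define a tensor product of motives on the stack of vector bundles.
As an application, every irreducible rank two local system with finite order determinant on a curve over a finite field is the realization of a finite-dimensional Chow motive.
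\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective geometrically connected curve over $k=\mathbf F_q$, with function field $K$.
The Langlands correspondence \cite{Dri88,Laf02} matches cuspidal automorphic representations $\pi$ of $\GL_n$ over $K$ with irreducible $\ell$-adic local systems $\sigma$ of rank $n$ on open subsets $U\subset X$.
It is realized in the cohomology of the stacks $\Sht_r\to U^{2r}$ of shtukas with $r$ zeros and $r$ poles.
Up to multiplicity, $\pi$ contributes the local system $\cV_r=(\sigma\boxtimes\sigma^\vee)^{\boxtimes r}$, see \cite{Laf18,LZ18}.
In particular, there is an isomorphism
\begin{equation}\label{eq:factor}
\cV_r\boxtimes\cV_{r'}\;\cong\;\cV_{r+r'}
\end{equation}
between pieces of the cohomology of $\Sht_r\times\Sht_{r'}$ and of $\Sht_{r+r'}$.

This isomorphism does not come from an evident map of stacks. Its origin is Drinfeld's lemma, which is a statement about fundamental groups.
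The Tate conjecture predicts that \eqref{eq:factor} is nevertheless induced by an algebraic cycle.
The analogous problem for Hilbert modular varieties goes back to Oda \cite{Oda82}.
For $n=2$ and $\sigma$ coming from an elliptic curve, cycles of this kind are the subject of the higher modularity conjecture of Logan and Weinstein \cite{LW22}, who construct them in examples.

The same problem is central to the program of Richarz and Scholbach, which aims to carry out V.~Lafforgue's construction with motives in place of $\ell$-adic sheaves.
They define motives of stacks of shtukas \cite{RS20} and prove the motivic Satake equivalence in equal and mixed characteristic \cite{RS21a,RS21b}.
Scholze \cite{Sch25} has completed the local version of this program, using that the relevant motives on the base are explicit.
Over a global curve there is no such description, and a Drinfeld lemma for Voevodsky motives is conjectural \cite{RS25}.
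One therefore has a motive $H_W$ for each representation $W$ of a power of the dual group, but no relation between $H_W\otimes H_{W'}$ and $H_{W\otimes W'}$.
A Langlands parameter is a tensor functor, so this relation is exactly what is missing.
The present paper constructs it for $\GL_n$.

\subsection{Results}
Motives have coefficients in $\Qq$.
Fix a non-zero effective divisor $N$ on $X$ and put $U=X\setminus N$.
Let $I$ be a finite set, and let $W$ be a representation of $\GL_n^I$ on which the diagonally embedded center acts trivially.
In \S\ref{sec:product} we define motives $H^d_W\in\DM(U^I)$.
They are the compactly supported motives of quasi-compact open substacks of the stack of shtukas of degree $d$ and level $N$, cut out by a generic character of the unitriangular subgroup of $\GL_n(\cO_N)$.
Up to central translation these open substacks exhaust the whole stack as $d\to\infty$.
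Every cuspidal representation contributes for suitable $N$.

\begin{theo}[Theorem \ref{thm:product}]
There are morphisms in $\DM(U^I)$,
\[H^d_W\otimes H^{d'}_{W'}\longrightarrow H^{d+d'}_{W\otimes W'},\]
which are associative, commutative, natural in $W$ and $W'$, and compatible with fusion of legs.
\end{theo}

\begin{theo}[Theorem \ref{thm:tate}]
Let $\sigma$ be geometrically irreducible, of any rank $n\ge2$ and with any ramification, and let $N$ be large.
For all $r,r'\ge1$ the product induces the isomorphism \eqref{eq:factor}.
In particular, \eqref{eq:factor} is induced by an algebraic cycle.
\end{theo}

The commutativity of the product holds modulo rational equivalence.
This transports relations among representations of $\GL_n$ to relations in Chow groups.
For example, the pairing between $\sigma\boxtimes\sigma^\vee$ and its dual is induced by a cycle whose $(n^2+1)$-st exterior power is \emph{rationally} trivial (Theorem \ref{thm:rank}).
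For $n=2$ we deduce the following.

\begin{theo}[Theorem \ref{thm:two}]\label{thm:introtwo}
Let $\sigma$ be an irreducible $\ell$-adic local system of rank two, with determinant of finite order, on a dense open subset of $X$.
There is a Chow motive $M$ over $K$ with $\ell$-adic realization $\sigma$ and $\bigwedge^3M=0$.
\end{theo}

Thus $M$ is finite-dimensional in the sense of Kimura \cite{Kim05}.
If $\sigma$ has infinite local monodromy somewhere, this follows from Drinfeld's theorem that a twist of $\sigma$ comes from an abelian variety.
In general, for instance if $\sigma$ is everywhere unramified, the existence of such an abelian variety is a conjecture, see \cite{KP21}.

The proof has two steps.
First we show that a suitable category of motives on the stack of vector bundles is a quotient of a tensor ideal in the free symmetric monoidal category on the curve.
So it carries a tensor product.
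Then we take the trace of Frobenius.

The first step is a motivic form of the Fourier expansion of automorphic forms on $\GL_n$.
This expansion was geometrized by Drinfeld, Laumon and Frenkel--Gaitsgory--Vilonen \cite{Dri83,Lau87,FGV02}, and we follow their sequence of Fourier transforms.
Beraldo \cite{Ber19} proved the full faithfulness of extended Whittaker coefficients for D-modules.
Kernels for such a tensor product were proposed by Kontsevich \cite{Kon09}, and the description of shtuka cohomology as a trace is developed in \cite{AGKRRV}.
Two points make the argument work for motives, where there is no $t$-structure.
Our level structure, a variant of Rodier's \cite{Rod75}, removes all constant terms from the Fourier expansion.
And the tensor product has a right adjoint given by a kernel, so it passes to traces.

We do not prove Theorem \ref{thm:introtwo} for $n\ge3$.
Corollary \ref{cor:criterion} reduces the construction of a finite-dimensional motive to the existence of one compactly supported cycle, which we can construct only when $\Sht_1$ is a family of surfaces.
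Nor do we prove Drinfeld's lemma for arbitrary motives with partial Frobenii, or treat groups other than $\GL_n$.

\section{Motivic kernels}

\subsection{Recollections on motives}
Fix a prime $\ell\nmid q$ and embeddings of $\Qq$ into $\Qq_\ell$ and $\mathbf C$.
A stack is an algebraic stack with affine diagonal, locally of finite type over $k$ or over an extension field.
We write $\DM(Y)$ for the category of motives with $\Qq$-coefficients on a stack $Y$, see \cite{CD19}, \cite[\S2]{RS20} and \cite[Appendix A]{Kha19}.
We use the functors $f^*$, $f_!$, $\otimes$ with base change, the projection formula, localization, homotopy invariance and purity.
The $\ell$-adic realization commutes with these functors.
Pullback to geometric points is conservative.
Universal homeomorphisms induce equivalences, and pullback along the absolute Frobenius is canonically isomorphic to the identity, cf.~\cite[\S2.2]{RS21b}.

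For $f\colon Y\to S$ we put $M_c(Y)=f_!\one$.
A \emph{Tate factor} is a motive $\one(-i)[-2i]$ with $i\in\mathbf Z$.
Over a field, an extension of finite sums of Tate factors splits.
A direct summand of such a sum is again such a sum, so it vanishes if its realization does.

Fix a non-trivial character $\psi$ of $k$ and let $\cL\in\DM(\mathbf A^1)$ be the corresponding summand of the Artin--Schreier covering.
The total space of this covering is $\mathbf A^1$, so the compactly supported motive of $\cL$ is zero.
Hence Fourier inversion for vector bundles holds in $\DM$, with the usual proof.
A superscript ``$-$'' means that $\psi$ is replaced by $\psi^{-1}$.

\subsection{Kernels}
Let $\cK_S$ be the 2-category whose objects are stacks over $S$ and where $\Hom(Y,Y')$ is the homotopy category of $\DM(Y\times_SY')$.
Its 1-morphisms are called \emph{kernels} and are composed by convolution.
It is symmetric monoidal and every object is self-dual \cite[\S4]{HM24}.
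We omit $S$ if $S=\operatorname{Spec}k$.
The functors $f^*$ and $f_!$ are given by kernels.

Adjunctions are always meant in $\cK_S$, so both adjoints are kernels.
If $f$ is smooth, then $f_!$ is a left adjoint and $f^*$ has a left adjoint.
If $f$ is proper and representable, then $f^*$ is left adjoint to $f_!$.
A direct summand of a kernel with a left (or right) adjoint has one as well.

Let a connected unipotent group $J$ act on $Y$, and let $\chi\colon J\to\mathbf G_a$ be a homomorphism.
We write $Y^\chi$ for the object whose motives are the $(J,\chi^*\cL)$-equivariant motives on $Y$.
It is the $\psi$-isotypic direct summand of $[Y/\tilde J]$, where $\tilde J\to J$ is the pullback of the Artin--Schreier covering.
We add such summands to $\cK_S$.
Equivariant motives form a full subcategory of $\DM(Y)$.

A \emph{commutative algebra} in $\cK$ is a symmetric pseudomonoid, not necessarily unital.
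If $R$ is one, an \emph{$R$-algebra} is an object $Y$ with a commutative algebra structure on $R\sqcup Y$ which extends that of $R$ and for which $Y$ is an ideal.

\begin{lemm}\label{lem:formal}
Let $g\colon Y\to Y'$ be a kernel with a fully faithful left or right adjoint $g'$. Let $\alpha$ be the counit or unit relating $g'g$ and $\id_Y$.
\begin{enumerate}
\item Precomposition with $g^{\times r}$ is fully faithful. Its essential image consists of the kernels which invert $\alpha$ in each variable.
\item Let $Y$ be an $R$-algebra. Suppose that $g\circ m$ inverts $\alpha$ in each $Y$-variable, where $m$ is the multiplication of $Y$ or the action of $R$. Then $Y'$ is an $R$-algebra in an essentially unique way such that $g$ is a homomorphism.
\item Suppose that $g'$ is a right adjoint. If $u\circ g$ is a left adjoint, then so is $u$.
\end{enumerate}
\end{lemm}

\begin{proof}
Precomposition with $g$ and with $g'$ are adjoint functors, and $gg'\cong\id$. This gives i).
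By i) the multiplication, the constraints and the identities between them descend uniquely, which gives ii).

For iii), let $v$ be right adjoint to $ug$. The functor $\Hom(-,v\cF)=\Hom(ug(-),\cF)$ inverts $\alpha$, so $v\cong g'gv$. Hence
$\Hom(u\cE,\cF)=\Hom(g'\cE,g'gv\cF)=\Hom(\cE,gv\cF)$.
This holds for kernels $\cE$, $\cF$ from any object and is compatible with precomposition. So $gv$ is right adjoint to $u$.
\end{proof}

\subsection{Frobenius traces}\label{sec:traces}
Let $Y$ be defined over $k$ and let $\Phi$ be an endomorphism of $Y\times S$ in $\cK_S$.
We write $\Tr(\Phi)\in\DM(S)$ for the categorical trace of the composite of $\Phi$ with the Frobenius of $Y$.
Concretely, one pulls back the kernel $\Phi$ to the graph of $\Fr_Y$ and applies $!$-pushforward to $S$.

Since the absolute Frobenius acts trivially on motives, kernels defined over $k$ commute with Frobenius.
This is compatible with composition, products and 2-morphisms.
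Let $u\colon Y\to Y'$ be a left adjoint defined over $k$, with right adjoint $u^R$.
Then a 2-morphism $u\Phi\to\Phi'u$ induces
\begin{equation}\label{eq:trace}
\Tr(\Phi)\to\Tr(u^Ru\Phi)\to\Tr(u^R\Phi'u)\cong\Tr(\Phi'uu^R)\to\Tr(\Phi').
\end{equation}
This construction is functorial and symmetric monoidal \cite{BZN21}, and it commutes with base change in $S$.

If $Y$ is quasi-compact, then $\Tr(\id_Y)$ is the space of $\Qq$-valued functions on $Y(k)$, tensored with $\one$.
For $Y^\chi$ one obtains the $(J(k),\psi\chi)$-equivariant functions.

\begin{lemm}\label{lem:local}
Let $Y$ and $Y'$ be quasi-compact stacks which are locally quotient stacks, or twists of such.
Let $u\colon Y\to Y'$ be a left adjoint in $\cK$ with constructible realization.
Then $\Tr(\id_Y)\to\Tr(\id_{Y'})$ is the integral operator whose kernel is the Frobenius trace function of $u$.
\end{lemm}

\begin{proof}
We may pass to the realization.
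A constructible complex $\cF$ on $Y$ is a left adjoint $Y\to\operatorname{Spec}k$.
The resulting functional on $\Tr(\id_Y)$ is the true local term of Frobenius on $\cF$.
By the theorem of Gaitsgory and Varshavsky \cite{GV20}, this is the trace function of $\cF$.
Apply this to $y^*$ and to $y^*\circ u$, for each $y\in Y'(k)$.
\end{proof}

\section{Whittaker models for motives}

\subsection{Bundles and Hecke functors}
Fix a trivialization $\omega$ of $\Omega_X(N)|_N$.
For $1\le r\le n$ put $L_r=\Omega_X(N)^{\otimes(r-n)}$; these line bundles are trivialized on $N$.
Let $\cM_r$ be the stack of coherent sheaves $M$ of rank $r$ with an isomorphism $\eta\colon M|_N\cong\cO_N^r$.
Thus $\cM_0$ classifies torsion sheaves on $U$.
Let $\cM'_r$ classify in addition a map $s\colon L_r\to M$ with $\eta\circ s|_N=e_1$.
We grade these stacks by $\deg M-\sum_{i\le r}\deg L_i$.

Let $\cB\subset\cM_n$ and $\cB'\subset\cM'_n$ be the open substacks of vector bundles, and let $p\colon\cB'\to\cB$ forget $s$.
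The group $J_r$ of upper unitriangular matrices over $\cO_N$ acts on $\cM_r$ and $\cM'_r$ by changing $\eta$.
It has the character $\chi(g)=\sum_i\Res(g_{i,i+1}\omega)$. We put $J=J_n$.

Let $R_d=[U^d/S_d]$ and $R=\bigsqcup_{d\ge0}R_d$.
Concatenation makes $R$ a commutative algebra in $\cK$.
Let $\widetilde\cM_{0,d}$ be the stack of torsion sheaves of length $d$ on $U$ with a complete flag.
It is smooth over $U^d$, and proper and small over $\cM_{0,d}$ \cite{Lau87}.
Let $\Spr_d$ be the pushforward of $\one$ to $U^d\times\cM_{0,d}$.

For $w\in S_d$, the group $\Hom(\Spr_d,w^*\Spr_d)$ is the top Chow group of the corresponding fiber product.
By smallness, it is unchanged by restriction to the locus of distinct points.
The obvious $S_d$-equivariant structure on this locus therefore extends uniquely.
As the coefficients are rational, this defines a kernel $\Spr\colon R\to\cM_0$.
It is a homomorphism for the Hall product on $\cM_0$: on flags this is concatenation, and equivariance can be checked over distinct points.
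The Hall algebra acts on $\cB$ and $\cB'$ through inclusions $E\subset E'$ with $E'/E\in\cM_0$.
We obtain actions, denoted $\act$, of $R$ on $\cB^\chi$ and $\cB'^\chi$, and $p_!$ is $R$-linear.

For $x\in U(S)$ let $V_x\in\DM(S\times R_1)$ be the graph of $x$.
We write $T_A$ for the action of an object $A\in\DM(S\times R)$.

\begin{lemm}\label{lem:wedge}
The object $\bigwedge^iV_x$ acts on $\cB$ through the correspondence of all $E\subset E'\subset E(x)$ with $E'/E$ of length $i$, tensored with $\one(-\binom i2)[-2\binom i2]$.
In particular, $\bigwedge^{n+1}V_x$ acts by zero, and $\bigwedge^nV_x$ acts by $E\mapsto E(x)$ up to a Tate factor.
\end{lemm}

\begin{proof}
Springer fibers are paved by affine spaces. So the stalks of $\Spr_i$ are sums of Tate factors, and the supports of its isotypic parts can be determined $\ell$-adically.
Over the diagonal of $U^i$, the part belonging to a partition $\lambda$ realizes to the intersection complex of the torsion sheaves of type $\lambda$.
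In particular, the sign part is supported on the sheaves $\cO_x^i$. There it is the top summand of the motive of a bundle of flag varieties.
\end{proof}

\subsection{The Poincar\'e functor}
Let $\mu=(D_1,\dots,D_n)$ be a tuple of effective divisors on $U$, defined over some field.
Let $\cN_\mu$ be the stack of $(E,\eta)\in\cB$ together with a flag whose graded pieces, from subobject to quotient, are identified with $L_n(D_n),\dots,L_1(D_1)$.
We require that $\eta$ carries the flag and these identifications to the standard ones.
The composite $L_n\to L_n(D_n)\to E$ defines a map $\cN_\mu\to\cB'$.

Call $\mu$ \emph{dominant} if $D_1\ge\dots\ge D_n$.
The extension classes of adjacent graded pieces, rigidified by $\eta$, lie in $H^1(\Omega_X(D_r-D_{r-1}))$.
If $\mu$ is dominant, the sum of their images in $H^1(\Omega_X)$ is a function $f_\mu$ on $\cN_\mu$.
We normalize the sign of $\chi$ such that $f_\mu$ is equivariant.
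Let $\cP_\mu$ be the $!$-pushforward of $f_\mu^*\cL$ to $\cB'$, and put
\[\Poinc=\act(-,\cP_0)\colon R\longrightarrow\cB'^\chi .\]
The aim of this section is the following result.

\begin{theo}\label{thm:whit}
The kernel $\Poinc$ has a fully faithful left adjoint $\coeff\colon\cB'^\chi\to R$.
\end{theo}

We first construct the adjoint.
The map $s$ is injective on fibers, so $(M,s)\mapsto M/L_r$ defines a morphism $\cM'_r\to\cM_{r-1}$.
For $r=1$ this is a vector bundle, and we let $\Phi_1$ be the pullback along it.
For $r\ge2$ it is the vector bundle stack with fiber $R\Hom(\overline M,L_r(-N))[1]$ over $\overline M$.
Its Serre dual $\cE_r$ has fiber $\Hom(L_{r-1},\overline M)$ and contains $\cM'_{r-1}$ as a closed substack.
The pullback of $\cL$ along the duality pairing defines a kernel
$\Phi_r\colon\cM'^\chi_{r-1}\to\cM'^\chi_r$.

\begin{lemm}\label{lem:fourier}
For $r\ge2$ the kernel $\Phi_r$ is an equivalence.
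Up to a Tate factor depending only on the degree, its inverse is the transpose of $\Phi_r^-$.
\end{lemm}

\begin{proof}
Locally on $\cM_{r-1}$ we have $\cE_r=\ker(F^0\to F^1)$ and $\cM'_r=[F^{0\vee}/F^{1\vee}]$ for a map of vector bundles $F^0\to F^1$.
The Fourier transform on $F^0$ exchanges support in $\cE_r$ with equivariance under $F^{1\vee}$.
So the Fourier transform from $\cE_r$ to $\cM'_r$ is an equivalence, after any base change.
Its composite with the transpose for $\psi^{-1}$ vanishes off the diagonal of $\cE_r$.
On the diagonal it is the compactly supported motive of the vector bundle stack, which is a Tate factor.

The first row of $J_r$ acts on $\cM'_r$ by translations, through the boundary map
\[\Hom(\overline M|_N,L_r|_N)\to\mathrm{Ext}^1(\overline M,L_r(-N)).\]
This map is dual to the restriction of $s'\in\Hom(L_{r-1},\overline M)$ to $N$.
Hence $\chi$-equivariance under the first row corresponds to support in the locus $s'|_N=e_1$, which is $\cM'_{r-1}$.
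Finally, the Fourier transform commutes with $J_{r-1}$.
\end{proof}

The iterated fiber product of the $\cM'_r$ over the $\cM_{r-1}$ classifies inclusions $\cE\subset M$ with $\cE\in\cN_0$ and $M/\cE\in\cM_0$.
The sum of the duality pairings is $f_0(\cE)$.
Thus
\[\Poinc=j^*\circ\Phi_n\circ\dots\circ\Phi_1\circ\Spr,\]
where $j\colon\cB'\to\cM'_n$ is the open immersion.
Each factor has a left adjoint.
For $\Spr$ this holds because on $R_d$ it is a summand of the composite of the pullback to $\widetilde\cM_{0,d}$, a smooth map, with a proper pushforward.
So $\Poinc$ has a left adjoint $\coeff$.
Each of these left adjoints is a transpose up to Tate factors.
Hence $\coeff$ is the transpose of $\Poinc^-$, up to a Tate factor in each degree.

\subsection{Geometric fibers}
Let $\kappa$ be an algebraically closed extension of $k$.
A $\kappa$-point of $R$ is a divisor $D=\sum d_xx$ on $U_\kappa$, with automorphism group $\prod S_{d_x}$.
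A family $\lambda=(\lambda_x)$ of partitions of the $d_x$ gives an irreducible representation of this group, hence a skyscraper $\rho_\lambda\in\DM(R_\kappa)$.
If all $\lambda_x$ have at most $n$ parts, we identify $\lambda$ with the dominant tuple $D_r=\sum_x\lambda_{x,r}x$.

\begin{lemm}\label{lem:cs}
If some $\lambda_x$ has more than $n$ parts, then $\Poinc(\rho_\lambda)=0$.
Otherwise $\Poinc(\rho_\lambda)\cong\cP_\lambda$ up to a Tate factor.
\end{lemm}

\begin{proof}
The motive $\Poinc(\rho_\lambda)$ is the pushforward of $f_0^*\cL\otimes\Spr(\rho_\lambda)$ from the stack of inclusions $\cE\subset E$, where $\cE\in\cN_0$ and $E/\cE$ has divisor $D$.
As in Lemma \ref{lem:wedge}, $\Spr(\rho_\lambda)$ is supported on torsion sheaves of type $\le\lambda$.
Since $E/\cE$ is locally generated by $n$ elements, the first claim follows.

Saturating the flag of $\cE$ in $E$ stratifies this stack by the tuples $\mu=(D'_1,\dots,D'_n)$ with sum $D$.
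The stratum of $\mu$ maps to $\cN_\mu$. Let $K_\mu$ be the pushforward to $\cN_\mu$.

We claim that the stalks of $K_\mu$ are sums of Tate factors.
We may replace $\rho_\lambda$ by the regular representation. We then integrate $f_0^*\cL$ over chains $\cE=E_0\subset\dots\subset E_d=E$ of elementary modifications.
Recording which graded piece changes at each step paves the fiber by affine spaces.
On a cell, $\cE$ is obtained from a fixed lattice by a product of elements in affine root groups of the unitriangular loop groups at the points of $D$.
Up to a constant, $f_0(\cE)$ is the value on this product of an additive character of those loop groups.
So $f_0$ is affine linear on each cell, and the cell contributes either zero or a Tate factor.
This proves the claim.

The vanishing of $K_\mu$ can therefore be tested $\ell$-adically.
The geometric Casselman--Shalika formula \cite[Theorem 1]{FGV01}, see also \cite{NP01}, says that the realization of $K_\mu$ vanishes unless $\mu=\lambda$.

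Let $\mu=\lambda$. If $E/\cE$ has type $\le\lambda$, then $\cE\subset E(-D_n)$.
By induction on $n$, it follows that $\cE$ is the sum of the steps of the flag of $E$, twisted by $-D_n,\dots,-D_1$ respectively.
So the support meets the stratum in a section over $\cN_\lambda$.
On this section $f_0=f_\lambda$, and $E/\cE$ has type exactly $\lambda$.
On torsion sheaves of type $\lambda$ the motive $\Spr(\rho_\lambda)$ is a Tate factor, since their automorphism group is connected.
\end{proof}

For motives $\cF$, $\cF'$ on $\cB'_\kappa$, write $\langle\cF,\cF'\rangle\in\DM(\kappa)$ for the $!$-pushforward of $\cF\otimes\cF'$.

\begin{lemm}\label{lem:orth}
\begin{enumerate}
\item For dominant $\lambda$ and $\mu$, the motive $\langle\cP_\lambda,\cP^-_\mu\rangle$ is zero if $\lambda\ne\mu$, and a Tate factor if $\lambda=\mu$.
\item Let $\cF$ be $\chi$-equivariant. If $\langle\cF,\cP^-_\mu\rangle=0$ for all dominant $\mu$ over all algebraically closed extensions of $\kappa$, then $\cF=0$.
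\end{enumerate}
\end{lemm}

\begin{proof}
We use induction on $n$.
The statement is unchanged if all $L_r$ are twisted by a line bundle trivialized on $N$.
For $n=1$ we have $\cB'=\bigsqcup_dU^{(d)}$, and the $\cP_\mu$ are the skyscrapers.

For $n>1$, consider the locus in $\cB'$ where the zero divisor of $s$ is a given $D_n$.
After twisting by $D_n$, it is the preimage in $\cM'_n$ of the open substack of vector bundles in $\cM_{n-1}$.
By Lemma \ref{lem:fourier}, $\Phi_n$ identifies equivariant motives on this locus with equivariant motives on the stack $\cB'$ for rank $n-1$.
It preserves the pairing up to a Tate factor.
By construction, $\cP_{(D_1,\dots,D_n)}$ is the extension by zero of $\Phi_n(\cP_{(D_1-D_n,\dots,D_{n-1}-D_n)})$ from this locus.
These loci are disjoint, and every geometric point lies in one of them.
Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whit}]
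By Lemma \ref{lem:cs}, the multiplicity of $\rho_\mu$ in the stalk of $\coeff(\cF)$ is $\langle\cF,\cP_\mu^-\rangle$ up to a Tate factor.
It is zero if some $\mu_x$ has more than $n$ parts.
By Lemma \ref{lem:orth} ii), the kernel $\coeff$ is conservative after any base change.

Let $\epsilon\colon\coeff\circ\Poinc\to\id$ be the counit.
We show that $\Poinc(\epsilon)$ is invertible.
This can be checked on geometric points of $R$, hence on the objects $\rho_\lambda$. We may assume $\Poinc(\rho_\lambda)\neq0$.
Lemma \ref{lem:orth} i) gives $\coeff\,\Poinc(\rho_\lambda)\cong\rho_\lambda\otimes t$ for a Tate factor $t$.
So $\epsilon$ is given by a map $\epsilon_0\colon t\to\one$.
By the triangle identity, $\Poinc(\epsilon)$ is split surjective.
Applying $\coeff$, we see that $\epsilon_0$ is split surjective, hence invertible.

Thus the adjunction is idempotent, so $\coeff$ inverts the unit.
Since $\coeff$ is conservative, the unit is invertible.
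\end{proof}

\section{The product on motives of shtukas}\label{sec:product}

\subsection{The tensor structure}
Let $j\colon\cU\to\cB$ be the open substack defined by $H^1(X,E(-N))=0$, and let $j'\colon\cU'\to\cB'$ be its preimage.
Each $\cU_d$ is quasi-compact.
The map $p\colon\cU'\to\cU$ is a torsor under a vector bundle, so $p_!$ has the fully faithful right adjoint $p^!$.
If $E\in\cU$ and $E\subset E'$ has finite colength, then $E'\in\cU$.
Hence $\cC=\cU^\chi$ and $\cU'^\chi$ are $R$-submodules, through $j_!$ and $j'_!$.
Put
\[\iota=\coeff\circ j'_!\circ p^!\colon\cC\longrightarrow R .\]
By Theorem \ref{thm:whit},
\begin{equation}\label{eq:section}
p_!\circ\Poinc\circ\iota\cong j_!.
\end{equation}

\begin{prop}\label{prop:tensor}
The $R$-module $\cC$ is a graded $R$-algebra.
Its multiplication $m\colon\cC\times\cC\to\cC$ is isomorphic to $\act\circ(\iota\times\id)$ and is a left adjoint.
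\end{prop}

\begin{proof}
Regard $R$ as an algebra over itself.
The composite of its multiplication with $\Poinc$ is $\act\circ(\id\times\Poinc)$.
This inverts the counit in the second variable, and so by commutativity also in the first.
By Theorem \ref{thm:whit} and Lemma \ref{lem:formal} ii), $\cB'^\chi$ is an $R$-algebra with multiplication $m'=\act\circ(\coeff\times\id)$.
This formula shows that $\cU'^\chi$ is an ideal, hence an $R$-algebra.

On this ideal we have $p_!\circ m'\cong\act\circ(\coeff\,j'_!\times p_!)$.
This inverts the unit $\id\to p^!p_!$ in the second variable, hence in both.
By Lemma \ref{lem:formal} ii) again, $\cC$ is an $R$-algebra, and
\[m\circ(p_!\times\id)\cong\act\circ(\coeff\,j'_!\times\id).\]
Precomposition with $p^!\times\id$ gives the formula for $m$.

The kernel $\act\colon R_d\times\cC\to\cC$ is a left adjoint.
Indeed, it is a summand of the kernel given by the stack of chains $E_0\subset\dots\subset E_d$ with $E_0\in\cU$.
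This stack is proper over $U^d\times\cU$ by means of $E_0$, and smooth over $\cU$ by means of $E_d$.
The kernels $\coeff$ and $j'_!$ are left adjoints as well.
So $m$ is a left adjoint by Lemma \ref{lem:formal} iii).
\end{proof}

\subsection{Shtukas}
Let $S=U^I$, with legs $x_i\in U(S)$.
By Lemma \ref{lem:wedge} and Schur--Weyl duality, sending the $i$-th standard representation $V$ to $V_{x_i}$ defines Hecke functors $T_A$ for all polynomial representations $A$ of $\GL_n^I$.
Proposition \ref{prop:tensor} provides isomorphisms
\begin{equation}\label{eq:bilinear}
m\circ(T_A\times T_{A'})\cong T_{A\otimes A'}\circ m
\end{equation}
on $\cC$. They are natural in $A$ and $A'$ and compatible with the associativity and commutativity constraints.

Now let $W$ be a representation of $\GL_n^I$ on which the diagonal center acts trivially.
Choose a tensor product $B$ of determinants such that $A=W\otimes B$ is polynomial.
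On $\cB$ the functor $T_B$ is invertible, and we put $T_W=T_B^{-1}T_A$. It preserves the degree.
On $\cC$ the functor $T_B$ is extension by zero along an open immersion, up to a Tate factor.
So it is a fully faithful left adjoint, and $j^*T_Wj_!=T_B^RT_A$.
We define
\[H^d_W=\Tr\big(j^*T_Wj_!\;\big|\;\cC_d\big)\in\DM(U^I).\]
This is functorial in $W$ and commutes with restriction to diagonals $U^{I'}\to U^I$, that is, with fusion.

For example, let $W=W_r=(V\boxtimes V^\vee)^{\boxtimes r}$.
By Lemma \ref{lem:wedge} and Lang's theorem, $H^d_W$ is then the $\psi\chi$-isotypic part for $J(k)$ of
\[M_c(Y_r)\big(r(n-1)\big)\big[2r(n-1)\big].\]
Here $Y_r\subset\Sht_r$ is the open substack of shtukas of level $N$ whose underlying bundle lies in $\cU_d$.
It is a Deligne--Mumford stack, smooth of relative dimension $2r(n-1)$ over $U^{2r}$.

\begin{theo}\label{thm:product}
There are morphisms $H^d_W\otimes H^{d'}_{W'}\to H^{d+d'}_{W\otimes W'}$ in $\DM(U^I)$ which are associative, commutative, natural in $W$ and $W'$, and compatible with fusion.
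\end{theo}

\begin{proof}
Write $W=A\otimes B^{-1}$ and $W'=A'\otimes B'^{-1}$.
Using \eqref{eq:bilinear} twice, and the counits for $T_B$ and $T_{B'}$, we get
\[T_{B\otimes B'}\circ m\circ(T_B^RT_A\times T_{B'}^RT_{A'})\cong m\circ(T_BT_B^RT_A\times T_{B'}T_{B'}^RT_{A'})\longrightarrow T_{A\otimes A'}\circ m .\]
By adjunction this is a 2-morphism
\[m\circ(j^*T_Wj_!\times j^*T_{W'}j_!)\longrightarrow j^*T_{W\otimes W'}j_!\circ m .\]
It is unchanged if $A$ and $B$ are tensored with a further determinant, because determinants act fully faithfully.
It inherits from \eqref{eq:bilinear} its naturality and its compatibility with the constraints and with base change.
The kernel $m$ is a left adjoint, and $m$ and its constraints are defined over $k$.
So we can apply the symmetric monoidal construction \eqref{eq:trace}.
\end{proof}

\subsection{Automorphic functions}
The motive $H^d_{\one}$ is the space of equivariant functions on $\cU_d(k)$, tensored with $\one$.
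Let $\pi$ be a cuspidal representation whose central character has finite order.
We assume that $\pi$ is unramified on $U$ and that all multiplicities of $N$ are large.
Let $K_N$ be the principal congruence subgroup.

\begin{lemm}
The space $\pi^{K_N}$ contains a non-zero $(J(k),\psi\chi)$-equivariant form $f_\pi$.
\end{lemm}

\begin{proof}
This is a local question at a place $v$ of multiplicity $a$ in $N$.
Let $\Gamma$ be the preimage in $\GL_n(\cO_v)$ of the unitriangular group modulo $\mathfrak m_v^a$.
Fix a Whittaker functional $l$ on $\pi_v$ for a character of conductor zero, and a vector $v_0$ with $l(v_0)\ne0$.
Conjugate $\Gamma$ by a diagonal matrix such that $\psi\chi$ becomes this character on the unitriangular part.
The conjugated group is the product of its unitriangular and its lower triangular part.
The latter is congruent to $1$ modulo $\mathfrak m_v^a$, so it fixes $v_0$ if $a$ is large. The character is trivial on it.
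Hence $l$ does not vanish on the equivariant average of $v_0$.
\end{proof}

We view $f_\pi$ as a $\Qq$-valued function on $\cB(k)$ and write $f^d$ for its restriction to degree $d$.
Cusp forms have finite support modulo the center. So $f^d$ is supported in $\cU_d$ for $d\gg0$.

\begin{prop}\label{prop:functions}
There is a multiplicative functional $\vartheta\colon\bigoplus_dH^d_{\one}\to\one$ such that $\vartheta(f^d)\ne0$ and
\[f^d\cdot f^{d'}=\vartheta(f^d)\,f^{d+d'}\ne0\]
for all large $d,d'\in n\mathbf Z$.
Moreover, $f^0$ is non-zero, and up to a scalar it does not depend on the choice of $f_\pi$.
\end{prop}

\begin{proof}
The kernels $\iota$ and $\act$ are $!$-pushforwards along morphisms of finite type whose stabilizers are finite or unipotent. So they are constructible.
We apply Lemma \ref{lem:local} and the trace formula to $m\cong\act\circ(\iota\times\id)$.
This shows that $f\cdot f'=T(f)f'$.
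Here $T(f)$ is the spherical Hecke operator by which the function $\iota(f)$ on $R(k)$ acts. It is homogeneous of the same degree as $f$.
Let $w$ be the trace function of $p_!\cP_0$. It has finite support in degree zero.
By \eqref{eq:section}, $T(f)w=f$.

Let $\theta$ be the Hecke character of $\pi$, and let $\vartheta_0$ be the Petersson product with $f_\pi$.
Then $\vartheta_0(Tf)=\theta(T)\vartheta_0(f)$, so $\vartheta_0(f)=\theta(T(f))\vartheta_0(w)$.
Taking $f=f^d\ne0$ for some large $d$, we see that $\vartheta_0(w)\ne0$.
Hence $f^0\ne0$, and so $f^d\ne0$ for all $d\in n\mathbf Z$.
Put $\vartheta=\vartheta_0/\vartheta_0(w)$.
Then $\vartheta(f)=\theta(T(f))$, so $\vartheta$ is multiplicative and $f\cdot f^{d'}=\vartheta(f)f^{d+d'}$.
Also $\vartheta(f^d)$ is a non-zero multiple of the norm of $f^d$.

If $g_\pi$ is another choice, then commutativity gives $\vartheta(f^d)g^{d+d'}=\vartheta(g^{d'})f^{d+d'}$. This proves the last claim.
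\end{proof}

\subsection{The realization}
From now on $n\ge2$, and we assume that the local system $\sigma$ of $\pi$ is geometrically irreducible.
Choose a divisor of degree one on $U$. It generates a lattice $\Xi$ in the center.
After a constant twist of finite order, $\pi$ is $\Xi$-invariant.
Let $\mathcal H^i_W$ be the $i$-th cohomology sheaf of the realization of $\Tr(T_W\mid\cB_0)$.
It is the degree zero component of the cohomology sheaf of \cite{Laf18}.
We need the following known results.

\begin{theo}[V.~Lafforgue, Xue, Zhu]\label{thm:known}
\begin{enumerate}
\item The sheaves $\mathcal H^i_W$ are ind-lisse on $U^I$.
\item The sheaf $\mathcal H^0_W$ has a lisse subsheaf $\mathcal H_W[\pi]\cong W(\sigma)\otimes\pi^{K_N}$.
This is functorial in $W$ and compatible with fusion and with $\GL_n(\cO_N)$.
It is also compatible with the $n$-th powers of the partial Frobenii, taken modulo $\Xi$.
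For $W=\one$ it consists of the restrictions of the forms in $\pi^{K_N}$ to degree zero.
\item Let $n=2$ and $W=V\boxtimes V^\vee$. There is a spherical Hecke operator $h$ of degree zero, with coefficients in $\Qq$, which acts on $\bigoplus_i\mathcal H^i_W$ as a projector onto $\mathcal H_W[\pi]$. It can be chosen away from any finite set of places.
\end{enumerate}
\end{theo}

Part i) is the main theorem of \cite{Xue20b}.
Part ii) is \cite[Proposition 1.2, Corollaire 2.1]{LZ18}, which describes the generalized eigenspace of $\pi$ in the cuspidal cohomology modulo $\Xi$, in all cohomological degrees.
The constant twists of $\pi$ by $n$-th roots of unity are pairwise non-isomorphic, so this eigenspace projects injectively to the component of degree zero.

For iii) we use \cite{Xue20a}. The cuspidal cohomology is finite-dimensional, and the quotient by it embeds Hecke-equivariantly into the cohomology of shtukas for the diagonal torus.
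The eigenvalues of pairs of Hecke characters of bounded level form a closed set which does not contain $\pi$.
So some Hecke operator kills the quotient and all reducible parameters, but not $\pi$.
The remaining eigenvalues are algebraic, so we can multiply by a further operator to project onto $\pi$ and its constant quadratic twist.
The part of even degree of this operator does the same. Modulo $\Xi$ it has degree zero.

Choose a non-zero effective divisor $D_0$ on $U$, and let $d$ run through the positive multiples of $n\deg D_0$.
Twisting by multiples of $D_0$ identifies the $\cU_d$ with an exhausting sequence of open substacks of $\cB_0$.
We put $H_W=\operatorname{colim}_dH^d_W$.
Let $\cV_W$ be the $\psi\chi$-isotypic part of $\mathcal H_W[\pi]$.
By Proposition \ref{prop:functions}, $\cV_W\cong W(\sigma)$, and $\cV_{\one}$ is spanned by $f^0$.

The sheaf $\cV_W$ is constructible. So it lifts to the cohomology of $H^d_W$ for $d\gg0$, and two lifts agree after increasing $d$.
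We fix such lifts, compatible with the finitely many morphisms under consideration.

\begin{theo}\label{thm:tate}
Let $r,r'\ge1$, and let $d,d'$ be large.
The product $H^d_{W_r}\boxtimes H^{d'}_{W_{r'}}\to H_{W_{r+r'}}$ induces an isomorphism
\[\cV_{W_r}\boxtimes\cV_{W_{r'}}\xrightarrow{\ \cong\ }\cV_{W_{r+r'}}.\]
This isomorphism is induced by an algebraic cycle on $(Y_r\times Y_{r'})\times_{U^{2r+2r'}}Y_{r+r'}$.
\end{theo}

\begin{proof}
The exterior product is the special case of Theorem \ref{thm:product} in which $W$ and $W'$ involve disjoint sets of legs.
Restrict to the small diagonal and choose non-zero invariant vectors $a\colon\one\to W_r$ and $a'\colon\one\to W_{r'}$.
Then $a(f^d)$ and $a'(f^{d'})$ are sections of $\cV_{W_r}$ and $\cV_{W_{r'}}$.
By naturality and Proposition \ref{prop:functions}, their product is $\vartheta(f^d)(a\otimes a')(f^{d+d'})$.
This is a section of $\cV_{W_{r+r'}}$. It is non-zero because $a\otimes a'$ is split injective.

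The source is an irreducible lisse sheaf, so the product is injective on it.
Its image and $\cV_{W_{r+r'}}$ are irreducible lisse subsheaves of an ind-lisse sheaf, and they meet in a stalk.
So they are equal.

Finally, compose the product with the Poincar\'e pairing of $Y_{r+r'}$.
The result is a morphism from the compactly supported motive of the fiber product to a Tate factor.
Such morphisms are the elements of a Chow group of the fiber product.
The cycle obtained in this way induces the trilinear form which is dual to our isomorphism.
\end{proof}

\section{Finite-dimensional motives}

\subsection{A pairing of finite rank}
In this section $W=V\boxtimes V^\vee$. Consider the pairing over $U^2$
\[\phi\colon H^d_W\otimes H^d_{W^\vee}\longrightarrow H^{2d}_{W\otimes W^\vee}\longrightarrow H^{2d}_{\one}\xrightarrow{\ \vartheta\ }\one .\]

\begin{theo}\label{thm:rank}
\begin{enumerate}
\item For $b=n^2+1$, the morphism $\phi^{\otimes b}$ vanishes on $\bigwedge^bH^d_W\otimes(H^d_{W^\vee})^{\otimes b}$ in $\DM(U^2)$.
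\item For $d\gg0$, the realization of $\phi$ is a perfect pairing between $\cV_W$ and $\cV_{W^\vee}$.
\end{enumerate}
\end{theo}

\begin{proof}
The product is associative, commutative and natural, and $\vartheta$ is multiplicative.
So $\phi^{\otimes b}$ is the composite
\[(H^d_W)^{\otimes b}\otimes(H^d_{W^\vee})^{\otimes b}\to H^{bd}_{W^{\otimes b}}\otimes H^{bd}_{(W^\vee)^{\otimes b}}\to H^{2bd}_{\one}\to\one .\]
The map $(H^d_W)^{\otimes b}\to H^{bd}_{W^{\otimes b}}$ is $S_b$-equivariant, and $\bigwedge^bW=0$. This proves i).

For ii), restrict to the diagonal and precompose with the coevaluations $\one\to W$ and $\one\to W^\vee$.
On $f^d\otimes f^d$ the result is $n\,\vartheta(f^d)^2\ne0$.
A non-zero pairing between irreducible lisse sheaves is perfect.
\end{proof}

We recall a standard identity \cite[\S7.2]{AK02}.
Let $e$ be an endomorphism of a dualizable motive over a field, with $\bigwedge^{b}e=0$.
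Taking the partial trace over $b-1$ factors gives
\begin{equation}\label{eq:ch}
\sum_{i=0}^{b-1}(-1)^i\operatorname{tr}\big(\textstyle\bigwedge^ie\big)\,e^{b-i}=0 .
\end{equation}
The traces lie in $\Qq$ and can be computed in the realization.

\begin{coro}\label{cor:criterion}
Let $L$ be a field with a morphism $\operatorname{Spec}L\to U^2$.
Suppose that there is a morphism $\gamma\colon\one\to H_W\otimes H_{W^\vee}$ in $\DM(L)$ whose realization is a non-degenerate element of $\cV_W\otimes\cV_{W^\vee}$.
Then there is a motive $M$ with $\bigwedge^{n^2+1}M=0$ and realization $\cV_W$, which is a direct summand of $H^d_W$ for all large $d$, compatibly with the transition maps.
If $\gamma$ factors through $P\otimes H_{W^\vee}$ for a Chow motive $P$ mapping to $H_W$, then $M$ is a Chow motive.
\end{coro}

\begin{proof}
For large $d$, the morphism $\gamma$ factors through $H^d_W\otimes H^d_{W^\vee}$, and its realization lies in the chosen lifts.
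Contracting $\gamma$ with $\phi$ gives an endomorphism $e$ of the dualizable motive $H^d_W$.
By Theorem \ref{thm:rank}, $\bigwedge^{n^2+1}e=0$. Moreover the realization of $e$ has image $\cV_W$ and is invertible on $\cV_W$.

Let $Q$ be its characteristic polynomial on $\cV_W$.
By \eqref{eq:ch}, $e\,Q(e)=0$. So $1-Q(e)/Q(0)$ is an idempotent which is a multiple of $e$.
Let $M$ be its image. It has realization $\cV_W$.
Since $e$ is invertible on $M$, we have $\bigwedge^{n^2+1}M=0$.
If $e$ factors through $P$, then $M$ is a summand of $P$.

For $d'>d$, contraction of $\gamma$ with the pairing in degree $d'$ gives a map $H^{d'}_W\to H^d_W\to M$.
Its restriction to $M$ is invertible in the realization, hence invertible by \eqref{eq:ch}.
\end{proof}

\subsection{Surfaces}
Let $L$ be a finitely generated extension of $k$.
Passing to its perfection does not change $\DM(L)$, and we do so freely.
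For a smooth projective $P$ write $\mathrm h(P)=M_c(P)$.
Let $\cT\subset\DM(L)$ be the thick subcategory generated by the $\mathrm h(C)$ with $\dim C\le1$.

\begin{lemm}\label{lem:onemotives}
The composite of two morphisms in $\cT$ which vanish on $\ell$-adic cohomology is zero.
\end{lemm}

\begin{proof}
By duality, $\cT$ is opposite to the bounded derived category of Deligne 1-motives up to isogeny, with coefficients extended to $\Qq$.
The abelian category of these 1-motives has cohomological dimension at most one \cite{Org04,BVK16}.
On it, the realization is exact \cite{PL19} and is given by the Tate module.
It is faithful, also after extension of scalars, as one checks on the graded pieces of the weight filtration.
So each of the two morphisms has only $\mathrm{Ext}^1$-components. Their composite lies in a group $\mathrm{Ext}^2=0$.
\end{proof}

Let $Y$ be a smooth separated Deligne--Mumford stack of finite type and dimension two over $L$.
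Choose a dense open $Y^\circ\subset Y$ which is a gerbe over a smooth surface, and a smooth compactification $P$ of this surface.
The motive $\mathrm h(P)$ is the direct sum of an object of $\cT$ and of
\[Q_Y=t^2(P)\oplus\mathrm h^3(P)\oplus\mathrm h^4(P),\]
where $t^2(P)$ is the transcendental part \cite{KMP07}.

\begin{lemm}\label{lem:triangle}
There is a triangle $B_Y\to M_c(Y)\to Q_Y$ with $B_Y\in\cT$.
Every morphism $M_c(Y)\to M_c(Y')$ extends to a morphism of these triangles.
On $\ell$-adic cohomology, $B_Y\to M_c(Y)$ is injective.
\end{lemm}

\begin{proof}
For a smooth projective curve $C$, the groups $\Hom(\mathrm h(C),\mathrm h(P)[i])$ are the motivic cohomology groups of $C\times P$ in weight one, that is, units and divisor classes.
The summand $Q_Y$ does not contribute to them \cite{KMP07}.
So $Q_Y$ is right orthogonal to $\cT$.

The maps $M_c(Y^\circ)\to M_c(Y)$ and $M_c(Y^\circ)\to\mathrm h(P)\to Q_Y$ have cones in $\cT$.
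By orthogonality, the second map extends uniquely to $M_c(Y)$, and its fiber $B_Y$ lies in $\cT$.
Orthogonality also gives the functoriality.

The cohomology of $Q_Y$ restricts to zero on the curve at infinity in $P$, because $t^2(P)$ is orthogonal to divisors.
So $H^*_c(Y^\circ)$ surjects onto it, and hence so does $H_c^*(Y)$. This proves the last claim.
\end{proof}

\subsection{Rank two}
Now let $n=2$, and suppose that $\sigma$ has infinite geometric monodromy.
Let $y$ be a closed point of $U$ and let $L=K\otimes_kk(y)$, the function field of $U\times y$.
Over $L$, let $\mathcal S$ and $\mathcal S'$ be the stacks of shtukas of level $N$ and degree zero for $W$ and for $W^\vee$.
They are smooth, separated and of dimension two.

\begin{prop}\label{prop:copairing}
Over $L$ there is a morphism $\gamma$ as in Corollary \ref{cor:criterion} which factors through a Chow motive.
\end{prop}

\begin{proof}
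Let $h$ be as in Theorem \ref{thm:known} iii), chosen away from $y$.
It is a linear combination of finite \'etale correspondences, so it acts on $M_c(\mathcal S)$ and $M_c(\mathcal S')$.
Let $Y\subset\mathcal S$ be a quasi-compact open substack such that $\mathcal H_W[\pi]$ lifts to $H^2_c(Y)(1)$.

The Galois constituents of the cohomology of $B_Y(1)$ either have negative weight or have finite image.
Those of $\mathcal H_W[\pi]$ have weight zero and infinite image.
So $h$ kills the image of the cohomology of $B_Y$ in that of $\mathcal S$.
We can therefore choose quasi-compact open substacks $Y'$ and $Y''$ such that $h$ induces maps $M_c(Y)\to M_c(Y')\to M_c(Y'')$ which kill the cohomology of $B_Y$ and of $B_{Y'}$, respectively.
By Lemma \ref{lem:triangle}, the induced maps $B_Y\to B_{Y'}\to B_{Y''}$ vanish on cohomology.
By Lemma \ref{lem:onemotives}, their composite is zero.
Thus $h^2\colon M_c(Y)\to M_c(\mathcal S)$ factors through $Q_Y$.
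Precomposing with the projection, we obtain
\[s\colon\mathrm h(P)\longrightarrow M_c(\mathcal S).\]

There is an isomorphism $\delta\colon\mathcal S\to\mathcal S'$.
It dualizes the bundles, twists them by a divisor on $U$ to restore the degree, and replaces $\eta$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right){}^t\eta^{-1}$.
This isomorphism inverts $\chi$ and transposes Hecke operators of degree zero.
The same construction, applied to $\delta(Y)$ with the same $P$, gives $s'\colon\mathrm h(P)\to M_c(\mathcal S')$.
Let $\beta$ be the pairing between $H^2_c(\mathcal S)$ and $H^2_c(\mathcal S')$ given by $\delta$ and Poincar\'e duality.
Then $\beta(hv,v')=\beta(v,hv')$. Moreover, $\beta$ pairs the $\psi\chi$-isotypic part on either side only with the $\psi\chi$-isotypic part on the other.

On each component of $P$, scale the intersection form so that it agrees with the Poincar\'e pairing of the gerbe $Y^\circ$.
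Let $\tilde\gamma$ be the image of the corresponding coevaluation $\one\to\mathrm h(P)^{\otimes2}(2)[4]$ under $s\otimes s'$.
Its realization is $\sum_is(e_i)\otimes s'(e_i^*)$, for dual bases $e_i$, $e_i^*$ of the transcendental part of $H^2(P)$.
It lies in $\mathcal H_W[\pi]\otimes\mathcal H_{W^\vee}[\pi]$.

Let $v\in\mathcal H_W[\pi]$.
By the comparison of constituents above, $v$ lifts to $H^2_c(Y^\circ)$. Let $\bar v\in H^2(P)$ be the image of a lift.
The $e_i^*$ lift as well, to classes $\tilde e^*_i$. We get
\[\beta(v,s'e_i^*)=\beta(v,h\tilde e_i^*)=\beta(v,\tilde e^*_i)=\langle\bar v,e_i^*\rangle .\]
Hence the contraction of $\tilde\gamma$ with $\beta(v,-)$ is $s(\bar v)=hv=v$.
Let $\gamma$ be the component of $\tilde\gamma$ which is $\psi\chi$-isotypic in both factors.
The same identity holds for $\gamma$ and all $v\in\cV_W$. So $\gamma$ is non-degenerate.
\end{proof}

\begin{theo}\label{thm:two}
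Let $\sigma$ be an irreducible $\Qq_\ell$-local system of rank two on a dense open subset of $X$, with determinant of finite order.
There is a Chow motive $M$ over $K$, with coefficients in $\Qq$, such that $\bigwedge^3M=0$ and the $\ell$-adic realization of $M$ is $\sigma$, placed in degree zero.
\end{theo}

\begin{proof}
If the geometric monodromy is finite, then $\sigma$ has finite image and we take an Artin motive.
Otherwise the geometric monodromy group contains $\mathrm{SL}_2$.
By \cite{Dri88}, $\sigma$ corresponds to a cuspidal representation $\pi$, and the preceding results apply for suitable $N$.
Constant twists of finite order are harmless, since they are Artin motives.

Let $\beta_1,\beta_2$ be the Frobenius eigenvalues of $\sigma^\vee$ at $y$.
By Chebotarev's theorem we can choose $y$ of odd degree $a$ such that $\beta_1/\beta_2$ is not a root of unity.
(Only finitely many roots of unity lie in quadratic extensions of the $\ell$-adic coefficient field of $\sigma$.)
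Proposition \ref{prop:copairing} and Corollary \ref{cor:criterion} give a Chow motive $M_1$ over $L$ with $\bigwedge^5M_1=0$ and realization $\sigma\otimes\sigma^\vee_y$.
Let $M_2$ be its pushforward to $K$.
Over $L$, the motive $M_2$ is a sum of conjugates of $M_1$, so it is evenly finite-dimensional.
Its realization is
\[\bigoplus_{\beta^a\in\{\beta_1,\beta_2\}}\sigma\otimes\beta^{\deg}.\]

Consider the square of the partial Frobenius at the second leg, followed by the translation in $\Xi$ which restores the degree.
This is a universal homeomorphism of $\mathcal S$ over $K$ and commutes with $J(k)$. So it acts on the pushforward of $H_W$ to $K$.
Since $M_1$ is a summand of $H_W^d$ for all large $d$, we obtain an endomorphism of $M_2$.
By Theorem \ref{thm:known} ii), it acts on the summand indexed by $\beta$ through $\beta^{\pm2}$, with a sign independent of $\beta$.
These numbers are pairwise distinct by the choice of $y$.
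Homologically trivial endomorphisms of $M_2$ are nilpotent \cite{Kim05}, so the projectors onto the eigenspaces lift to idempotents.
We get an evenly finite-dimensional Chow motive $M_3$ with realization $\sigma\otimes\beta^{\deg}$.

It remains to remove the twist.
By \cite{Dri88,Laf02}, $\beta$ is an algebraic number which is a unit away from $q$, and all its conjugates have absolute value one.
Choose $t\ge1$ such that $q^t\beta^{-1}$ is integral, and let $\alpha$ be a $2t$-th root of this number.
Then $\alpha$ is a Weil $q$-integer of weight one.
By Honda--Tate theory \cite{Tat71}, it is the Frobenius eigenvalue of a rank one summand $P_\alpha$ of $\mathrm h^1$ of an abelian variety over $k$.
The Chow motive $P_\alpha^{\otimes2t}(t)[2t]$ is even and invertible, with Frobenius eigenvalue $\beta^{-1}$.
Let $M$ be its tensor product with $M_3$.
Then $M$ has realization $\sigma$ and is evenly finite-dimensional of dimension two. So $\bigwedge^3M=0$ by \cite{Kim05}.
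\end{proof}

\end{document}
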